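# An FPRAS for Kostka numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a fully polynomial randomized approximation scheme (FPRAS) for the number of semistandard Young tableaux of a given straight or skew shape and a given content. We also give a polynomial-time almost uniform sampler. The shape and content are arbitrary and are written in binary. This proves the Kostka-number half of a conjecture of Mulmuley and Sohoni. It also gives an FPRAS for the weight multiplicities of all parabolic Verma modules in type A. The main tool is a Bochner inequality on a complex of half-integer fillings of the shape.

## 1. Introduction

Let $\nu\subseteq\lambda$ be partitions with at most $m$ parts, and let $\mu\in\mathbb Z_{\ge0}^n$. The Kostka number $K_{\lambda/\nu,\mu}$ counts semistandard tableaux of shape $\lambda/\nu$ and content $\mu$. For $\nu=\varnothing$, these numbers are the weight multiplicities of the irreducible polynomial representations of $\mathrm{GL}_n$.

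### Previous results

Narayanan [N1] proved that computing Kostka numbers from binary input is #P-complete. He asked for an FPRAS for Kostka numbers and for Littlewood–Richardson coefficients, and recorded the conjecture of Mulmuley and Sohoni that both exist [N1, §5]. He later gave an approximation scheme for a restricted class of Littlewood–Richardson coefficients [N2].

The estimates that apply to every Kostka number come from Gurvits's capacity method.

- Huh, Matherne, Mészáros and St. Dizier [HMMS] proved that normalized Schur polynomials are Lorentzian. Brändén, Leake and Pak [BLP] bounded the coefficients of such polynomials in terms of capacity.
- Leake and Morales [LM] gave capacity bounds for the Kostant partition function. Leake and Mohammadi Yekta [LMY] improved these and extended them to parabolic Verma modules.
- Leake and Zhang [LZ] gave the best general algorithm I know of. It is deterministic and approximates $K_{\lambda,\mu}$ within a factor of essentially $(e(n+|\lambda|)/n)^n$, in time polynomial in $n$ and $|\lambda|$.

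In general these estimates lose a factor at least exponential in $n$.

Chen and Liu [CL] recently gave an FPRAS for the common bases of two matroids. It covers contingency tables and integer flows with polynomially bounded entries. Tableaux are not directly of this form: Gelfand–Tsetlin polytopes with fixed content can have non-integral vertices [DM], unlike intersections of two integral polymatroids.

### New results

**Theorem 1.** *There is a randomized algorithm that, given $\lambda,\nu,\mu$ and $\varepsilon\in(0,1)$, runs in time polynomial in $m$, $n$, $\log(2+\lambda_1)$ and $1/\varepsilon$, and returns $\widehat K$ with*
$$\Pr\big[(1-\varepsilon)K_{\lambda/\nu,\mu}\le \widehat K\le(1+\varepsilon)K_{\lambda/\nu,\mu}\big]\ge 3/4 .$$
*If $K_{\lambda/\nu,\mu}>0$, then within the same time bound one can sample a tableau of shape $\lambda/\nu$ and content $\mu$, encoded as a Gelfand–Tsetlin pattern, within total variation distance $\varepsilon$ of uniform.*

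**Corollary 2.** *With unbounded rank and binary input, there is an FPRAS for each of the following:*

1. *weight multiplicities in a tensor product of any number of irreducible polynomial representations of $\mathrm{GL}_n$;*
2. *weight multiplicities in parabolic Verma modules of $\mathfrak{sl}_n$, and in particular the type A Kostant partition function.*

Contingency tables are the case of symmetric powers in part 1; I make no priority claim for that case. The exponents in the running time are large and not optimized. I do not prove the Littlewood–Richardson half of the conjecture.

### Method and credits

The overall plan follows Chen and Liu [CL]. We replace a hard constraint by a penalty, prove a Poincaré inequality by a discrete Bochner argument in the style of [BCDP], and learn external fields by convex optimization.

The main new difficulty is column strictness. We handle it by passing through massless fillings that violate it (§3). Eliminating these states produces the tower moves of Luby, Randall and Sinclair [LRS]. The diagonal terms of our local quadratic forms resemble those of Chan and Pak for linear extensions [CP].

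The Bochner inequality gives a log-concavity theorem and a Poincaré inequality (§4). The Poincaré constant depends only on the ranges of the coordinates that the test function uses. This lets us treat binary input by separating coordinates of small and large range (§§5–6), an idea used for contingency tables by Cryan and Dyer [CD].

## 2. Notation

Fix the shape $\lambda/\nu$ and $n\ge2$; the case $n=1$ is trivial. The boxes are the pairs $(r,c)$ with $\nu_r<c\le\lambda_r$, with rows numbered downwards. If two boxes are the northwest and southeast corners of a rectangle, the whole rectangle lies in the shape.

A *tableau* $T$ is a filling by $[n]=\{1,\dots,n\}$ that is weakly increasing along rows and strictly increasing down columns. Its content is $k(T)\in\mathbb Z^n$, and $K(k)$ denotes the number of tableaux of content $k$. For a vector $k$ and $A\subseteq[n]$, write $k_A=\sum_{i\in A}k_i$. The unit vectors are $\mathbf e_i$, and $\alpha_j=\mathbf e_j-\mathbf e_{j+1}$.

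The *pattern* of $T$ is the array
$$x_{r,j}=\nu_r+\#\{\text{entries}\le j\text{ in row }r\},\qquad r\in[m],\ 0\le j\le n .$$
Patterns are exactly the integer arrays satisfying
$$x_{r,0}=\nu_r,\qquad x_{r,n}=\lambda_r,\qquad x_{r+1,j}\le x_{r,j-1}\le x_{r,j}.\tag{1}$$
We identify a tableau with its pattern, and call $(r,j)$ a *coordinate on level $j$*. Put
$$N=m(n+1),\qquad L=N\lceil\log_2(2+\lambda_1)\rceil .$$
There are $N$ coordinates and at most $e^L$ tableaux.

An *interval of tableaux* is a nonempty set $\Omega$ consisting of all tableaux that obey prescribed lower and upper bounds in $[n]$ on each entry. Bounds on coordinates are of this form, because $x_{r,j}\ge c$ is equivalent to $T(r,c)\le j$ for a box $(r,c)$.

A weight $W:\mathbb Z^n\to(0,\infty)$ is *admissible* if
$$W(k)=\prod_{A\in\mathcal A}\psi_A(k_A),$$
where any two members of the set family $\mathcal A$ are nested or disjoint, and each $\psi_A:\mathbb Z\to(0,\infty)$ is log-concave. Put
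$$\theta_A(t)=\frac{\psi_A(t)\psi_A(t-2)}{\psi_A(t-1)^2}\le1,\qquad
\theta_{ij}(k)=\frac{W(k)\,W(k-\mathbf e_i-\mathbf e_j)}{W(k-\mathbf e_i)\,W(k-\mathbf e_j)}=\prod_{A\ni i,j}\theta_A(k_A).$$
The members of $\mathcal A$ containing both $i$ and $j$ form a chain. Telescoping along it gives, for all $y\in\mathbb R^n$,
$$Q_k(y):=\sum_{i,j}(1-\theta_{ij}(k))\,y_iy_j=\sum_{A\in\mathcal A}\big(1-\theta_A(k_A)\big)\Big(\prod_{A'\supsetneq A}\theta_{A'}(k_{A'})\Big)y_A^2\ \ge0.\tag{2}$$

## 3. A Bochner inequality for tableaux

Fix an interval $\Omega$, with its entry bounds, and an admissible weight $W$.

### 3.1 The complex

A *cell* is a filling of the shape by elements of $\frac12\mathbb Z$ that obeys the entry bounds and is weakly increasing along both rows and columns.

- A *hole* is a box with a non-integer entry.
- A *conflict* is a pair of vertically adjacent boxes with the same integer entry.
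- Cells with zero, one and two holes are called *vertices*, *edges* and *faces*.

The vertices without conflicts are the elements of $\Omega$. The content $k(C)$ of a cell counts only its integer entries.

Rounding the hole of an edge $E$ down or up gives its endpoints $E^-$ and $E^+$. The *corners* of a face are the vertices obtained by rounding both holes. A face is a *domino* if its holes are adjacent and have equal entries; the left or upper hole is then its *first box*. Every other face is a *square*. A square has four corners. A domino has three, which form a path with two *end corners*.

For $j\in[n-1]$, let $h_j\ge0$ be a function on boxes that is weakly decreasing along rows and columns. These functions will be chosen in §4. With $[t]_0^1=\min(1,\max(0,t))$, define
$$z(C)=\exp\Big(-2\sum_j\sum_b h_j(b)\,[C(b)-j]_0^1\Big)\le1,\qquad \widehat w(C)=W(k(C))\,z(C).$$
The *weight* $w(C)$ is $\widehat w(C)$ if $C$ has no conflict, and $0$ otherwise.

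A *move* $p$ at a vertex $X$ changes one entry by $\pm1$ and produces another vertex $X^p$. Let $E_p$ be the edge between them, and let $i(p)$ be the entry of $X$ that is changed. Given a real function $u$ on vertices, put
$$d_p=u(X^p)-u(X),\qquad \zeta_p=\frac{z(E_p)}{z(X)},\qquad v_p=\zeta_pd_p,\qquad I_p=w(E_p)\,d_p .$$
At the vertex $X$, let $I_b$ be the sum of $I_p$ over the moves acting on the box $b$. Let $y_i(X)$ be the sum of $I_p$ over the moves with $i(p)=i$. The *current* through an edge is
$$I(E)=w(E)\big(u(E^+)-u(E^-)\big).$$

### 3.2 The sum of squares

Let $X$ be a corner of a face $F$. If two moves $p,p'$ at $X$ lead to other corners of $F$, put $q_{F,X}=2d_pd_{p'}$. Otherwise $X$ is an end corner of a domino and exactly one move $p$ does so; put $q_{F,X}=d_p^2$. Summing over the corners of $F$ gives
$$\sum_X q_{F,X}=\begin{cases}2(u_{00}-u_{01}-u_{10}+u_{11})^2&\text{for a square with corner values }u_{00},u_{01},u_{10},u_{11},\\ (u_0-2u_1+u_2)^2&\text{for a domino with corner values }u_0,u_1,u_2.\end{cases}$$
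Let $M_X=\sum_Fw(F)\,q_{F,X}$, summed over the faces with corner $X$. Then
$$\sum_XM_X\ge0.\tag{3}$$

We now write out $M_X$. The conflicts of a face with corner $X$ are the conflicts of $X$ that avoid both holes. Any two moves $p,p'$ on different boxes, each performed halfway, give a face $F$, and $z(F)=z(X)\zeta_p\zeta_{p'}$.

The remaining faces at $X$ are dominoes with end corner $X$. Suppose such a domino $F$ has first box $b$, other box $b'$, entries $j+\frac12$, and move $p$. The move either lowers $b$, so that $\zeta_p=e^{h_j(b)}$, or raises $b'$, so that $\zeta_p=e^{-h_j(b')}$. In both cases
$$z(F)=z(X)\,\zeta_p^2\,\rho_F,\qquad \rho_F:=e^{-(h_j(b)-h_j(b'))}\le1 .$$

Therefore, with $k=k(X)$,
$$M_X=z(X)\sum_{p,p'}c_{pp'}\,W(k-\mathbf e_{i(p)}-\mathbf e_{i(p')})\,v_pv_{p'}.\tag{4}$$
The coefficients are as follows.

- For $p\ne p'$, $c_{pp'}=1$ if the moves act on different boxes and every conflict of $X$ contains one of these boxes. Otherwise $c_{pp'}=0$.
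- $c_{pp}$ is the sum of $\rho_F$ over the conflict-free dominoes with end corner $X$ and move $p$.

### 3.3 Local estimates

Let $P(X)$ be the set of moves at $X$ that act on a box lying in a conflict. Assume for now that
$$\sum_{p\in P(X)}v_p=0\qquad\text{for every vertex }X\notin\Omega.\tag{5}$$

A box that can be lowered is not in conflict with the box above it. A box that can be raised is not in conflict with the box below it. So *a box on which a move acts lies in at most one conflict*.

**No conflict.** All dominoes with end corner $X$ are horizontal, and there is at most one for each move. If two moves act on $b$, then $b$ has no equal horizontal neighbour, and both moves have $c_{pp}=0$. Put $c_b=c_{pp}$ if exactly one move $p$ acts on $b$, and $c_b=0$ otherwise.

Here $I_p=z(X)W(k-\mathbf e_{i(p)})v_p$ for every move. So (4) and (2) give
$$w(X)M_X=\Big(\sum_pI_p\Big)^2-Q_k(y(X))-\sum_b(1-c_b)\,\theta_{X(b)X(b)}(k)\,I_b^2.\tag{6}$$

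**One conflict.** Let the conflict consist of $b$ above $b'$, both with entry $j$. The only possible moves on these boxes are $p$, lowering $b$, and $q$, raising $b'$. If either move does not exist, set its $v$, $I$ and $c$ values to zero.

No edge at $X$ other than $E_p$ and $E_q$ has positive weight. Condition (5) says $v_p+v_q=0$, which is equivalent to $I_p+I_q=0$. For any other move $p'$, the cross terms in (4) that involve $p'$ add up to a multiple of $(v_p+v_q)v_{p'}=0$.

We claim that also $c_{p'p'}=0$. A domino contributing to it would contain exactly one of $b,b'$, and $p'$ would act on its other box. It cannot be vertical, since $X$ has only one conflict. Monotonicity leaves two possibilities: it lowers $b$ together with the left neighbour of $b$, or it raises $b'$ together with the right neighbour of $b'$. In either case $X$ contains a $2\times2$ block of entries $j$, and hence a second conflict. This proves the claim.

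Only four dominoes can contribute to $c_{pp}+c_{qq}$:

1. Lower $b$ and its right neighbour. This requires that neighbour to have entry $j$.
2. Raise $b'$ and $b$. This requires that $b$ has no right neighbour with entry $j$.
3. Raise $b'$ and its left neighbour. This requires that neighbour to have entry $j$.
4. Lower $b$ and $b'$. This requires that $b'$ has no left neighbour with entry $j$.

Types 1 and 2 exclude each other, and so do types 3 and 4. Let $c_b$ be $\rho_F$ for the domino of type 1 or 2, or $0$ if there is none. Then $c_{pp}+c_{qq}\le1+c_b$. Since $v_q=-v_p$ and $I_b=I_p$,
$$\widehat w(X)M_X=(c_{pp}+c_{qq}-2)\,\theta_{jj}(k)\,I_b^2\le-(1-c_b)\,\theta_{jj}(k)\,I_b^2.\tag{7}$$

**At least two conflicts.** Every edge at $X$ has weight zero. We claim that $M_X\le0$.

Two boxes on which moves act meet at most two conflicts. The same holds for the two boxes of a domino with end corner $X$. Indeed, if they are lowered, neither is in conflict with an outside box above it, and the case of raising is symmetric. Moreover, if such a domino meets two conflicts, then these form a $2\times2$ block or a column of three boxes.

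So $M_X=0$ unless there are exactly two conflicts. In that case let their entries be $j_1$ and $j_2$. Let $V_1$ and $V_2$ be the sums of $v_p$ over the moves acting on a box of the first and of the second conflict. The off-diagonal part of (4) is
$$z(X)\,W(k-\mathbf e_{j_1}-\mathbf e_{j_2})\cdot2V_1V_2 .$$

Diagonal terms occur only for a $2\times2$ block or a column of three. There, the only possible moves in $P(X)$ lower the northwest box or raise the southeast box. These moves belong to different conflicts. For each of them at most one domino meets both conflicts, so $c_{pp}\le1$. Hence in every case, by (5),
$$M_X\le z(X)\,W(k-\mathbf e_{j_1}-\mathbf e_{j_2})\,(V_1+V_2)^2=0.\tag{8}$$

### 3.4 The inequality

Call a pair $(X,b)$ *regular* if $X\in\Omega$, or if $X$ has exactly one conflict and $b$ is its upper box. For a regular pair put
$$R_{X,b}=\frac{(1-c_b)\,\theta_{X(b)X(b)}(k(X))\,I_b^2}{\widehat w(X)}\ \ge0 .$$
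The definitions in §3.3 give the following property.

$(*)$ *Either $c_b=0$, or $c_b=\rho_F$ for a domino $F$ with first box $b$ and entries $X(b)\pm\frac12$. If two moves act on $b$, then $c_b=0$.*

For $f:\Omega\to\mathbb R$ write $\|f\|_w^2=\sum_{X\in\Omega}w(X)f(X)^2$.

**Proposition 3.** *Suppose $\sum_{X\in\Omega}w(X)f(X)=0$. There is a function $u$ on vertices such that*
$$\sum_pI_p=\begin{cases}-w(X)f(X)&\text{at }X\in\Omega,\\0&\text{at all other vertices,}\end{cases}\tag{9}$$
*and*
$$\sum_{X\in\Omega}\frac{Q_{k(X)}(y(X))}{w(X)}+\sum_{(X,b)\text{ regular}}R_{X,b}\ \le\ \|f\|_w^2.\tag{10}$$

*Proof.* We first check that $\Omega$ is connected by edges of positive weight. It is closed under entrywise maximum. If $T\le T'$ are distinct, choose a box where they differ such that they agree at its right and lower neighbours. Raising that entry of $T$ by one gives an element of $\Omega$ closer to $T'$.

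Equation (9) is a weighted graph Laplace equation whose right side sums to zero on each connected component. It therefore has a solution. This solution satisfies (5) at the vertices with one conflict.

The values of $u$ at vertices with two or more conflicts do not enter (9). At such a vertex, (5) is either vacuous or says that $u(X)$ is a weighted average of certain values $u(X^p)$. Replacing all these values simultaneously by their averages maps a large cube continuously into itself. A fixed point of this map satisfies (5) everywhere.

Now substitute (6), (7), (8) and (9) into (3). ∎

## 4. Log-concavity and a Poincaré inequality

Let $\pi$ be the probability measure on $\Omega$ proportional to $W(k(T))$.

**Theorem 4.** *Let $A$ be a maximal member of $\mathcal A$. Then the sequence*
$$r(t)=\sum_{T\in\Omega:\ k_A(T)=t}\ \prod_{A'\ne A}\psi_{A'}(k_{A'}(T))$$
*is log-concave and has no internal zeros.*

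*Proof.* The sequence $r$ does not depend on $\psi_A$, so we may choose $\psi_A$ freely. The law of $k_A$ under $\pi$ is proportional to $\psi_Ar$. Take $\psi_A$ strictly log-concave, and take all $h_j=0$.

Let $f=\varphi(k_A)$ have mean zero, and write $\nabla\varphi(t)=\varphi(t)-\varphi(t-1)$. Apply Proposition 3. The values of $I_p$ at the two ends of an edge cancel, so (9) gives
$$\|f\|_w^2=-\sum_X\sum_pI_p\,\big[\varphi(k_A(X))-\varphi(k_A(E_p))\big]=-\sum_X\nabla\varphi(k_A(X))\,y_A(X).$$
Vertices outside $\Omega$ contribute nothing. Indeed, at a vertex with one conflict, the two moves of positive weight change the same letter and their values $I_p$ sum to zero.

Since $A$ is maximal, (2) gives $Q_k(y)\ge(1-\theta_A(k_A))\,y_A^2$. By Cauchy–Schwarz and (10),
$$\operatorname{Var}_\pi\varphi(k_A)\le\mathbb E_\pi\,\frac{(\nabla\varphi(k_A))^2}{1-\theta_A(k_A)}.\tag{11}$$

Fix integers $s,s'$ with $s'\ge s+2$ and $r(s)>0$. Take $\varphi$ constant on $(-\infty,s]$ and on $[s',\infty)$. Choose $\psi_A$ positive and strictly log-concave on $[s,s']$. Give it the value $\delta^{i^2}$ at distance $i\ge1$ from this interval, and let $\delta\to0$. Then (11) holds for the law restricted to $[s,s']$, with $\theta_A(s+1)=0$ and with no contribution from $k_A=s$ on the right.

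Suppose $r(s')>0$ and $r$ vanishes strictly between $s$ and $s'$. For $\varphi(t)=\mathbf 1[t>s]$, the left side of (11) is positive and the right side is zero. So $r$ has no internal zeros.

Next suppose $r(s),r(s+1),r(s+2)>0$, and put $g=r(s)r(s+2)/r(s+1)^2$. For $a>0$, choose $\psi_A$ on $[s,s+2]$ so that the three probabilities are proportional to $1,\ a,\ ga^2/2$. Then $\theta_A(s+2)=1/2$. Let $Z=1+a+ga^2/2$, and let $\varphi$ take the values $0,1,2$. Inequality (11) becomes
$$\frac{a+2ga^2}{Z}-\frac{(a+ga^2)^2}{Z^2}\le\frac{a+ga^2}{Z}.$$
Thus $g\le(1+ga)^2/Z$. Letting $a\to0$ gives $g\le1$. ∎

Apply Theorem 4 to the set of all tableaux, with $A=\{j\}$ and with $\psi_{\{i\}}(t)=\delta^{|t-k_i|}$ for $i\ne j,j+1$. Letting $\delta\to0$ gives
$$K(k)^2\ge K(k+\alpha_j)\,K(k-\alpha_j).\tag{12}$$
For straight shapes, (12) is due to [HMMS].

Write $T\sim T'$ if the two patterns differ by plus or minus the indicator vector of a *diagonal segment* $\{(r+i,j+i):0\le i\le l\}$.

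**Theorem 5.** *Suppose there are reals $\xi_1\ge\dots\ge\xi_n$ and $\Lambda\ge1$ such that*
$$\Lambda^{-1}e^{\xi_i}\le \frac{W(k+\mathbf e_i)}{W(k)}\le\Lambda e^{\xi_i}\qquad\text{for all }k\text{ and }i.\tag{13}$$
*Let $H\ge1$ be an integer, and let $S$ be a set of coordinates such that*

*(a) each coordinate in $S$ varies by at most $H$ over $\Omega$, and*

*(b) $S$ contains every coordinate on each level $j$ with $\xi_j>\xi_{j+1}$.*

*If $f$ depends only on the coordinates in $S$, then*
$$\operatorname{Var}_\pi f\le 11\,n^3mH(H+m)\Lambda^4\sum_{\{T,T'\}:\ T\sim T'}\min(\pi(T),\pi(T'))\,\big(f(T)-f(T')\big)^2 .$$

*Proof.* **Step 1: choice of $h_j$.** Let $D_j$ be the smallest straight Young diagram whose row $r$ has length at least $\max_\Omega x_{r,i}$ whenever $(r,i)\in S$ and $1\le i\le j$. Then $D_1\subseteq D_2\subseteq\cdots$. Put
$$\chi=\frac1{2nmH(H+m)},\qquad h_j(b)=\begin{cases}\chi\cdot(\text{hook length of }b\text{ in }D_j)&\text{if }b\in D_j,\\0&\text{otherwise.}\end{cases}$$
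The function $h_j$ is weakly decreasing along rows and columns. It drops by at least $\chi$ from a box of $D_j$ to its right or lower neighbour.

Let $T\in\Omega$. A nonempty row $r'$ of $D_j$ has length $\max_\Omega x_{r,i}$ for some $(r,i)\in S$ with $r\ge r'$ and $i\le j$. By (a) and (1), this length is at most $x_{r,i}(T)+H\le x_{r',j}(T)+H$. So each row of $D_j$ has at most $H$ boxes with $T(b)>j$, and each of them has hook length at most $H+m$. Hence
$$e^{-1}\le z(T)\le1\qquad(T\in\Omega).\tag{14}$$
Subtract a constant from $f$ so that $\sum_\Omega wf=0$, and take $u$ from Proposition 3.

**Step 2: bounding currents.** Let $E$ be an edge of positive weight whose hole $b$ has entry $j+\frac12$. Call $E$ *active* if $b\in D_j$, and put
$$\omega(E)=W(k(E))\,e^{\xi_{j+1}}.$$

Given an active edge $E$, set $E_0=E$ and $X_i=E_i^+$. If $X_i\in\Omega$ and $b$ can be raised at $X_i$, let $E_{i+1}$ be the edge of that move. Otherwise stop and set $l=i$. Then $l<n$, and every pair $(X_i,b)$ is regular.

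All the edges $E_i$ have content $k(E)$. By (13) and the monotonicity of $\xi$, we have $\widehat w(X_i)\le\Lambda\,\omega(E)$. Also by (13), every diagonal value $\theta_{ii}$ is at least $\Lambda^{-2}$.

For $i<l$, two moves act on $b$ at $X_i$. So $c_b=0$ and $I_b=I(E_{i+1})-I(E_i)$ there. At $X_l$ we have $I_b=-I(E_l)$. Moreover $1-c_b\ge1-e^{-\chi}\ge\chi/2$ at $X_l$, by $(*)$ and because $b\in D_{j'}$ for all $j'\ge j$.

The values $I_b$ at $X_0,\dots,X_l$ sum to $-I(E)$. Cauchy–Schwarz therefore gives
$$\frac{I(E)^2}{\omega(E)}\le\frac{2n\Lambda^3}{\chi}\sum_{i=0}^lR_{X_i,b}.$$
A pair $(X,b)$ arises from at most $n$ edges $E$, since $E$ agrees with $X$ outside $b$. By (10),
$$\sum_{E\text{ active}}\frac{I(E)^2}{\omega(E)}\le\frac{2n^2\Lambda^3}{\chi}\,\|f\|_w^2.\tag{15}$$

**Step 3: eliminating conflicts.** A vertex with one conflict has at most one downward and at most one upward edge of positive weight. By (9) the two carry the same current, which is zero if either is missing. So the edges with nonzero current split into increasing paths of constant current. Each path has both ends in $\Omega$ and all interior vertices outside $\Omega$.

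Such a path, from $T$ to $T'$, raises in turn consecutive boxes $b_0,\dots,b_l$ of one column. These lie in rows $r,\dots,r+l$ and have entries $j,\dots,j+l$ in $T$. The path lowers the coordinates $(r+i,j+i)$ by one, so $T\sim T'$, and the pair $T,T'$ determines the path. All its edges have content
$$k(T)-\mathbf e_j=k(T')-\mathbf e_{j+l+1}.$$
Summation by parts in (9) gives
$$\|f\|_w^2=\sum_{\text{paths }T\to T'}I(\text{path})\,\big(f(T')-f(T)\big).\tag{16}$$

Suppose $f(T)\ne f(T')$. Let $i$ be the last index with $(r+i,j+i)\in S$, and let $E$ be the edge of the path with hole $b_i$. Since $T(b_i)=j+i$, the column of $b_i$ is at most $x_{r+i,j+i}(T)$. So $E$ is active. By (b) and the choice of $i$, we have $\xi_{j+i+1}=\xi_{j+l+1}\le\xi_j$. Hence
$$\omega(E)\le\Lambda\min\big(W(k(T)),W(k(T'))\big).$$

Apply Cauchy–Schwarz to (16), using this edge for each path, and then use (15). This gives
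$$\|f\|_w^2\le\frac{2n^2\Lambda^4}{\chi}\sum_{\{T,T'\}:\ T\sim T'}\min\big(W(k(T)),W(k(T'))\big)\big(f(T)-f(T')\big)^2 .$$
Finally, (14) gives $\operatorname{Var}_\pi f\cdot\sum_\Omega W\le\sum_\Omega Wf^2\le e\|f\|_w^2$, and $4e<11$. ∎

## 5. Relaxing the content

From now on, "polynomial" means polynomial in $m$, $n$, $\log(2+\lambda_1)$ and $1/\varepsilon$.

### 5.1 Standard facts

For each $j\in[n-1]$, the crystal operators partition the tableaux into *$j$-strings* $T_0,\dots,T_l$ (see [BS]). These satisfy $k(T_{i+1})=k(T_i)-\alpha_j$, and $k(T_l)$ is $k(T_0)$ with entries $j$ and $j+1$ exchanged.

The strings are defined by bracketing the letters $j$ and $j+1$ in the row reading word. These letters form at most $2m$ runs, so one can jump any distance along a string in polynomial time.

It follows that $K$ is symmetric, by bijections computable in polynomial time. It also follows that moving a unit of content from a larger entry to a smaller one does not decrease $K$. We may assume $\mu_1\ge\dots\ge\mu_n$ and $|\mu|=|\lambda|-|\nu|$.

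Put $\bar x_{r,j}=\min(\lambda_r,\nu_{r-j})$, where $\nu_i=\infty$ for $i\le0$. Tableaux exist if and only if $\bar x_{r,n}=\lambda_r$ for all $r$, and we assume this. Then $\bar x$ is the pattern of the tableau whose columns read $1,2,3,\dots$. Its content $\kappa$ is weakly decreasing. Put
$$\delta_j=\kappa_{[j]}-\mu_{[j]}.$$
Every tableau, with pattern $x$ and content $k$, satisfies $x\le\bar x$ and
$$\sum_r(\bar x_{r,j}-x_{r,j})=\delta_j-(k_{[j]}-\mu_{[j]}).\tag{17}$$
So $K(\mu)=0$ if some $\delta_j<0$. Conversely, the unit transfers above show that $K(k)>0$ for every integer vector $k$ majorized by $\kappa$. We therefore assume that all $\delta_j\ge0$, so that $K(\mu)\ge1$.

### 5.2 Tight and loose levels

Set
$$\eta=N^{-2},\qquad R=\lceil100\,nLN^2/\varepsilon\rceil,\qquad \Theta=2n^2R,\qquad\beta=L/R .$$
Call level $j$ *tight* if $\delta_j\le\Theta$, and *loose* otherwise. Levels $0$ and $n$ are tight. For an integer vector $t$ indexed by the loose levels, put $\mu^t=\mu+\sum_jt_j\alpha_j$.

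**Lemma 6.** *On the cube $\|t\|_\infty\le R$, the function $\ln K(\mu^t)$ is finite and $\beta$-Lipschitz in $\ell_1$. For every $t$,*
$$\big|K(\mu^t)/K(\mu)-1\big|\le e^{\beta\|t\|_1}-1.$$

*Proof.* Let $U\subseteq[n]$ have size $i$ and contain exactly one of $j,j+1$. We claim that
$$\kappa_{[i]}-\mu_U\ge\delta_j/n.\tag{18}$$

Suppose first that $i\ge j$. Then $\mu_U\le\mu_{[i+1]}-\mu_{j+1}$. So the left side of (18) is at least $a:=\delta_i+\mu_{j+1}-\mu_{i+1}$, and $a\ge\delta_i$. Since $\delta_{i+1}\ge0$, for $j<l\le i$ we have $\mu_l-\kappa_l\le\mu_{j+1}-\kappa_{i+1}\le a$. Hence
$$\delta_j=\delta_i+\sum_{j<l\le i}(\mu_l-\kappa_l)\le na.$$

Now suppose that $i<j$. Then $\mu_U\le\mu_{[i-1]}+\mu_j$. So the left side is at least $a:=\delta_i+\mu_i-\mu_j$, and $a\ge\delta_i$. Since $\delta_{i-1}\ge0$, for $i<l\le j$ we have $\kappa_l-\mu_l\le\kappa_i-\mu_j\le a$. Again $\delta_j\le na$. This proves (18).

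Let $\|t\|_\infty\le2R$. If $U$ separates no pair $j,j+1$ with $j$ loose, then $\mu^t_U=\mu_U$. Otherwise (18) gives $\mu_U^t\le\mu_U+2nR\le\kappa_{[i]}$. So $\kappa$ majorizes $\mu^t$, and $0\le\ln K(\mu^t)\le L$.

By (12), this function is concave in each coordinate. On the cube of radius $R$, its unit increments are therefore at most $L/R$ in absolute value. This proves both statements on that cube. Outside it, $e^{\beta\|t\|_1}\ge e^L\ge2$ and $0\le K(\mu^t)/K(\mu)\le e^L$, which gives the stated bound. ∎

Let $\ell$ be the number of loose levels, and put
$$G=\sum_te^{-\eta\|t\|_1}=\coth(\eta/2)^\ell,\qquad Z_0=\sum_tK(\mu^t)\,e^{-\eta\|t\|_1}.$$
The function $s\coth s$ is increasing for $s>0$, and $n\beta/\eta\le\varepsilon/100$. Hence
$$\frac1G\sum_te^{-\eta\|t\|_1}\big(e^{\beta\|t\|_1}-1\big)\le(1-\beta/\eta)^{-n}-1\le\frac\varepsilon{50}.\tag{19}$$
By Lemma 6,
$$\big|Z_0/G-K(\mu)\big|\le\frac{\varepsilon}{50}\,K(\mu).\tag{20}$$
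It therefore suffices to approximate $Z_0$.

### 5.3 A good monotone field

Consecutive tight levels $j<j'$ determine a *block* of letters $B=\{j+1,\dots,j'\}$. Put $\Delta_B(k)=k_B-\mu_B$. For a loose level $j$, let $B$ be the block containing the letter $j$. Put $A_j=B\cap[j]$ and $t_j(k)=k_{A_j}-\mu_{A_j}$.

Call a tableau *balanced* if every $\Delta_B$ vanishes. Its content $k$ is then $\mu^{t(k)}$.

For a vector $\xi=(\xi_B)$ and $\gamma>0$, define
$$W_{\xi,\gamma}(k)=\exp\Big(\sum_B\big(\xi_B\Delta_B(k)-\gamma|\Delta_B(k)|\big)-\eta\sum_{j\text{ loose}}|t_j(k)|\Big).$$
This weight is admissible, and the blocks are the maximal members of its set family. It satisfies the bounds (13) with $\xi_i=\xi_B$ for $i\in B$ and $\Lambda=e^{\gamma+1}$. The balanced tableaux have total weight $Z_0$, for every $\xi$ and $\gamma$.

Let $\mathcal D$ be the set of vectors $\xi$ that are weakly decreasing in the order of the blocks and satisfy $\|\xi\|_\infty\le20n^2L$. Fix
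$$\gamma_0=\ln(10n),\qquad\gamma=\lceil3\gamma_0+2\rceil .$$

**Lemma 7.** *For some $\xi\in\mathcal D$, the total $W_{\xi,\gamma}$-weight of all tableaux is at most $2Z_0$.*

*Proof.* Put $a=e^{-\gamma_0}=1/(10n)$ and $\tau=a^2/(2nL)$. Let $\xi$ minimize, over all real vectors,
$$\ln\sum_TW_{\xi,\gamma_0}(k(T))+\frac\tau2\sum_B|B|\,\xi_B^2 .$$
The first term is nonnegative, because $K(\mu)\ge1$, and it is at most $L$ at $\xi=0$. So a minimizer exists and satisfies $\tau|B|\xi_B^2\le2L$ for each $B$. In particular $\|\xi\|_\infty\le20n^2L$.

Take expectations under the law on all tableaux proportional to $W_{\xi,\gamma_0}$. Stationarity gives
$$\mathbb E\Delta_B=-\tau|B|\xi_B,\qquad|\mathbb E\Delta_B|\le\sqrt{2\tau nL}=a.\tag{21}$$

Let $P$ be the law of $\Delta_B$. By Theorem 4, both $P(s)$ and $a^{-|s|}P(s)$ are log-concave with no internal zeros. Also $P(0)>0$. Hence $P(1)P(-1)\le a^2P(0)^2$.

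Suppose $P(-1)\le aP(0)$; the other case is symmetric. Then $P(-s)\le a^s$ for all $s\ge1$. So the negative part of $\Delta_B$ has mean at most $a/(1-a)^2\le2a$. By (21), $\mathbb E|\Delta_B|\le5a$. A union bound shows that a tableau is balanced with probability at least $1/2$. Thus the total $W_{\xi,\gamma_0}$-weight is at most $2Z_0$.

Next we show that $\xi$ is nearly monotone. Suppose $B$ precedes $B'$ and $\xi_{B'}>\xi_B+2\gamma_0+2$. For $i\in B$ and $i'\in B'$, (13) gives $W_{\xi,\gamma_0}(k+\mathbf e_{i'})\ge W_{\xi,\gamma_0}(k+\mathbf e_i)$ for all $k$. Pair each content with its image under the transposition of $i$ and $i'$. The symmetry of $K$ then gives $\mathbb Ek_{i'}\ge\mathbb Ek_i$. Averaging over the two blocks and using (21),
$$\frac{\mu_{B'}}{|B'|}-\tau\xi_{B'}\ \ge\ \frac{\mu_B}{|B|}-\tau\xi_B .$$
This is impossible, since $\mu$ is weakly decreasing and $\xi_{B'}>\xi_B$.

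Let $\xi'_B$ be the minimum of $\xi$ over $B$ and all earlier blocks. Then $\xi'\in\mathcal D$ and
$$0\le\xi_B-\xi_B'\le2\gamma_0+2\le\gamma-\gamma_0.$$
So $W_{\xi',\gamma}\le W_{\xi,\gamma_0}$ pointwise, and $\xi'$ is the required vector. ∎

## 6. Sampling the relaxed model

Let $\Omega$ be the interval of tableaux defined by
$$x_{r,j}\ge\bar x_{r,j}-\Theta\qquad\text{for all }r\text{ and all tight }j.$$
It contains $\bar x$. By (17), it contains every balanced tableau, and $|\Delta_B|\le(m+1)\Theta$ on it. For $\xi\in\mathcal D$, let
$$Z(\xi)=\sum_{T\in\Omega}W_{\xi,\gamma}(k(T)),$$
and let $\pi_\xi$ be the corresponding probability measure.

### 6.1 Narrow and wide coordinates

Order the coordinates by the transitive closure $\preceq$ of the inequalities in (1). Call the coordinates on tight levels *anchors*. To an anchor $a$ attach the real interval $[\bar x_a-\Theta,\ \bar x_a+N^2]$. The connected components of the union of these intervals are the *clusters*. Each has length at most
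$$H=N(\Theta+N^2).$$

A coordinate $v$ is *narrow* if $a\preceq v\preceq a'$ for anchors $a,a'$ whose intervals lie in the same cluster. Otherwise it is *wide*. On $\Omega$, the value of a narrow coordinate lies in its cluster, at distance at least $N^2$ from the right end.

Let $S$ be the set of narrow coordinates. Every anchor is narrow, so $S$ satisfies (a) and (b) of Theorem 5. Let $\Sigma=\{x_S:x\in\Omega\}$. The *fibre* of $\sigma\in\Sigma$ is the set of $x\in\Omega$ with $x_S=\sigma$.

We use one standard algorithmic result.

**Log-concave sampling and integration** (Lovász and Vempala [LV]). *Let $P$ be a full-dimensional rational polytope given by inequalities, and let $\phi$ be a sum of absolute values of rational affine functions. In time polynomial in the bit size of these data and in $1/\varepsilon'$, one can sample from the density proportional to $e^{-\phi}$ on $P$ with total variation error $\varepsilon'$. One can also estimate $\ln\int_Pe^{-\phi}$ to additive error $\varepsilon'$, with failure probability $\varepsilon'$.*

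The starting point and the inner and outer radii required in [LV] are supplied by linear programming. As usual, real quantities are computed to polynomially many bits and rejection loops are truncated. Subroutines are run with inverse-polynomial error, small enough for a union bound over all calls.

**Lemma 8.** *Given rational $\xi\in\mathcal D$ and $\sigma\in\Sigma$, one can sample from $\pi_\xi(\,\cdot\mid x_S=\sigma)$ and estimate the total weight of the fibre. This takes polynomial time for any inverse-polynomial total variation error and relative error.*

*Proof.* Let $d<N$ be the number of wide coordinates. We may assume $d\ge1$. For a wide coordinate $v$, put
$$\mathrm{lo}(v)=\max\{\sigma_{v'}:v'\in S,\ v'\preceq v\},\qquad \mathrm{hi}(v)=\min\{\sigma_{v'}:v'\in S,\ v'\succeq v\}.$$
Both sets are nonempty, because levels $0$ and $n$ are tight. The two values lie in different clusters, since otherwise $v$ would be narrow. As $\mathrm{lo}(v)\le\mathrm{hi}(v)$, it follows that
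$$\mathrm{hi}(v)-\mathrm{lo}(v)\ge N^2.\tag{22}$$

Let $P\subset\mathbb R^d$ be defined by those inequalities of (1) that involve a wide coordinate. The fibre is $P\cap\mathbb Z^d$. On the fibre, the weight is a known constant times $e^{-\phi}$, where $\phi=\eta\sum_j|t_j|$. Each wide coordinate occurs in exactly one $t_j$, with coefficient $1$. So $\phi$ is convex and
$$|\phi(y)-\phi(y')|\le\|y-y'\|_\infty/N .$$

Let $P^+$ be obtained by relaxing each inequality of $P$ by $1$. We claim that
$$\int_Pe^{-\phi}\ge e^{-2}\int_{P^+}e^{-\phi}.\tag{23}$$

Let $y^*$ minimize $\phi$ on $P^+$. Number the wide coordinates by an order-preserving bijection $\iota$ to $[d]$, and set
$$c_v=\min\Big(\mathrm{hi}(v)-N^2,\ \max\big(\mathrm{lo}(v),\ \max_{v'\preceq v,\ v'\text{ wide}}y^*_{v'}\big)\Big)+N\iota(v).$$
The first summand is order-preserving. By (22), it lies between $\mathrm{lo}(v)$ and $\mathrm{hi}(v)-N^2$. So $c$ satisfies every inequality of $P$ with slack at least $N$.

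A chain of coordinates has fewer than $N$ steps, and $y^*$ violates each step by at most $1$. Hence the second argument of the minimum lies in $[y_v^*,y_v^*+N]$, and $\mathrm{hi}(v)\ge y_v^*-N$. It follows that $\|c-y^*\|_\infty\le N^2$, so $\phi(c)\le\phi(y^*)+N$.

The map $y\mapsto(Ny+c)/(N+1)$ sends $P^+$ into $P$. By convexity it increases $\phi$ by at most $1$, and its Jacobian is at least $1/e$. This proves (23).

Now sample $y$ with density proportional to $e^{-\phi}$ on $P^+$. If $\lfloor y\rfloor\in P$, accept $\lfloor y\rfloor$ with probability
$$e^{\phi(y)-\phi(\lfloor y\rfloor)-1}\in[e^{-2},1].$$
For each integer point $x\in P$, the cube $x+[0,1)^d$ lies in $P^+$. So $x$ is output with probability exactly $e^{-\phi(x)-1}/\int_{P^+}e^{-\phi}$.

The floor function is monotone and fixes integers, so $y\in P$ implies $\lfloor y\rfloor\in P$. By (23), the acceptance probability is at least $e^{-4}$. Repetition gives the sampler. Estimating the acceptance probability and the integral gives the weight of the fibre. ∎

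### 6.2 The Markov chain

**Lemma 9.** *Given rational $\xi\in\mathcal D$, one can sample from $\pi_\xi$ and estimate $Z(\xi)$. This takes polynomial time for any inverse-polynomial total variation error and relative error.*

*Proof.* Define a chain on $\Sigma$. With probability $1/2$, stay at the current state $\sigma$. Otherwise:

1. Sample $x$ from $\pi_\xi(\,\cdot\mid x_S=\sigma)$, using Lemma 8.
2. Add to $x$ a uniformly chosen signed indicator vector of a diagonal segment, obtaining $x'$. There are at most $2N^2$ choices.
3. If $x'\in\Omega$, move to $x'_S$ with probability $\min(1,\pi_\xi(x')/\pi_\xi(x))$. In all other cases stay at $\sigma$.

This chain is reversible for the marginal $\bar\pi$ of $\pi_\xi$ on $\Sigma$. Its Dirichlet form is at least $1/(4N^2)$ times the sum in Theorem 5. Since $H$ and $\Lambda=e^{\gamma+1}=O(n^3)$ are polynomial, its spectral gap is at least inverse polynomial.

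We also need a lower bound on $\bar\pi$. Let $x\in\Omega$ have maximum weight, and let $\sigma\in\Sigma$. Replace $x_S$ by $\sigma$. Replace each wide value $x_v$ by the median of $\mathrm{lo}(v)$, $x_v$ and $\mathrm{hi}(v)$, with $\mathrm{lo}$ and $\mathrm{hi}$ computed for $\sigma$. The result lies in the fibre of $\sigma$, and no coordinate has changed by more than $H$.

The content has therefore changed by at most $2NH$ in $\ell_1$. By (13),
$$\ln\big(1/\bar\pi(\sigma)\big)\le L+2NH(20n^2L+\gamma+1).$$
A lazy reversible chain is within $\varepsilon'$ of stationarity after $\lceil\mathrm{gap}^{-1}\ln(1/(\varepsilon'\bar\pi_{\min}))\rceil$ steps [LP, Ch. 12]. So the chain mixes in polynomial time from $\bar x_S$. One more call to Lemma 8 gives a sample from $\pi_\xi$.

The same argument applies after fixing any set of narrow coordinates to jointly feasible values. The restricted set is again an interval of tableaux, and its fibres are unchanged. Their probabilities only increase under the conditioning.

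To estimate $Z(\xi)$, fix the narrow coordinates one at a time. Each has at most $H+1$ possible values. By sampling, we find a value of conditional probability at least $1/(2H+2)$, and estimate that probability with small relative error. A sample with that value starts the next chain.

At the end we have a state $\sigma$ and an estimate of $\bar\pi(\sigma)$. Since $Z(\xi)$ is the weight of the fibre of $\sigma$ divided by $\bar\pi(\sigma)$, Lemma 8 completes the estimate. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

The tests in §5.1 decide whether $K(\mu)=0$. Assume that $K(\mu)>0$.

**Finding a field.** The function $\Phi=\ln Z$ is convex on $\mathcal D$, and $\min_{\mathcal D}\Phi\le\ln(2Z_0)$ by Lemma 7. Its gradient is $\mathbb E_{\pi_\xi}\Delta$, where $\Delta=(\Delta_B)$. On $\Omega$ we have $\|\Delta\|_2\le\Gamma:=n(m+1)\Theta$. The diameter of $\mathcal D$ is at most $D:=40n^3L$.

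Starting at $\xi^1=0$, run $M=(4D\Gamma)^2$ steps of projected gradient descent:
$$\xi^{i+1}=\operatorname{proj}_{\mathcal D}\big(\xi^i-g^i/(4\Gamma^2)\big).$$
Here $g^i$ is an empirical mean of $\Delta$ under $\pi_{\xi^i}$. By Lemma 9 and Hoeffding's inequality, polynomially many samples ensure that, with high probability,
$$\|g^i-\nabla\Phi(\xi^i)\|_2\le\frac1{4D}\qquad\text{for all }i.$$
The projection is isotonic regression followed by clipping. It takes polynomial time and keeps bit lengths polynomial.

Let $\xi^*$ minimize $\Phi$ on $\mathcal D$. Expanding $\|\xi^{i+1}-\xi^*\|_2^2$ and telescoping gives
$$\frac1M\sum_{i=1}^M\langle g^i,\xi^i-\xi^*\rangle\le\frac{2\Gamma^2D^2}{M}+\frac18=\frac14 .$$
By convexity, the average $\bar\xi$ of $\xi^1,\dots,\xi^M$ satisfies $\Phi(\bar\xi)\le\Phi(\xi^*)+\frac12$. Therefore
$$\pi_{\bar\xi}(\text{balanced})=\frac{Z_0}{Z(\bar\xi)}\ge\frac1{2\sqrt e}>\frac14 .$$

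**Counting.** Use Lemma 9 to estimate $Z(\bar\xi)$ and $\pi_{\bar\xi}(\text{balanced})$, each with relative error $\varepsilon/10$. Return their product divided by $G$. By (20), the result is within a factor $1\pm\varepsilon$ of $K(\mu)$.

**Sampling.** Draw from $\pi_{\bar\xi}$ until a balanced tableau appears. Its content is $\mu^t$, and given $t$ it is uniform. By Lemma 6 and (19), the law of $t$ is within $\varepsilon/25$ in total variation of the law $e^{-\eta\|t\|_1}/G$.

For each loose level $j$ in turn, move the tableau along its $j$-string so that $t_j$ becomes zero. Report failure if the string is too short; failures count towards the total variation error.

Consider one such step, from content $k$ to content $k'$. Strings are symmetric, so every string that meets the content with the larger value of $|k_j-k_{j+1}|$ also meets the other. The step is therefore a bijection between subsets of size $\min(K(k),K(k'))$. It sends the uniform law on tableaux of content $k$ to a law within
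$$1-\frac{\min(K(k),K(k'))}{\max(K(k),K(k'))}$$
of the uniform law on tableaux of content $k'$.

By Lemma 6, the total error given $t$ is at most $\min(1,\beta\|t\|_1)$. This bound is trivial when $\|t\|_\infty>R$. By (19), its average is at most $\varepsilon/50+\varepsilon/25$. The errors of the subroutines can be made smaller than $\varepsilon/2$ in total. Finally, undo the sorting of $\mu$ by reflecting strings. ∎

### Proof of Corollary 2

For part 1, place the diagrams of the highest weights corner to corner, in disjoint rows and columns. The resulting skew Schur polynomial is the character of the tensor product, so Theorem 1 applies.

For part 2, let $f_i$ be the negative simple root vectors. Let $M(\lambda,J)$ be a parabolic Verma module, so that $a_i=\langle\lambda,\alpha_i^\vee\rangle\in\mathbb Z_{\ge0}$ for $i\in J$. Up to the shift of weights by $\lambda$, it is
$$U(\mathfrak n^-)\Big/\sum_{i\in J}U(\mathfrak n^-)f_i^{a_i+1}.$$
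When $J$ contains every simple root, this is the finite-dimensional irreducible module $V(\lambda)$ [Hum, §§2.6, 9.4].

Consider a weight $\lambda-\sum_ib_i\alpha_i$ with all $b_i\in\mathbb Z_{\ge0}$; every other weight has multiplicity zero. Define a dominant integral weight $\lambda'$ by $\langle\lambda',\alpha_i^\vee\rangle=a_i$ for $i\in J$ and $\langle\lambda',\alpha_i^\vee\rangle=b_i$ for $i\notin J$. The additional relations $f_i^{b_i+1}$ do not affect the component of degree $\sum_i b_i\alpha_i$. Hence
$$\dim M(\lambda,J)_{\lambda-\sum b_i\alpha_i}=\dim V(\lambda')_{\lambda'-\sum b_i\alpha_i}.$$
The right side is a Kostka number whose data have polynomial bit size. The case $J=\varnothing$ is the Kostant partition function. ∎

## References

[BCDP] A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, *Spectral gap estimates for interacting particle systems via a Bochner-type identity*, J. Funct. Anal. 232 (2006).

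[BLP] P. Brändén, J. Leake, I. Pak, *Lower bounds for contingency tables via Lorentzian polynomials*, Israel J. Math. 253 (2023).

[BS] D. Bump, A. Schilling, *Crystal Bases: Representations and Combinatorics*, World Scientific, 2017.

[CD] M. Cryan, M. Dyer, *A polynomial-time algorithm to approximately count contingency tables when the number of rows is constant*, J. Comput. System Sci. 67 (2003).

[CL] X. Chen, K. Liu, *An FPRAS for counting common bases of two matroids*, arXiv:2610.06724.

[CP] S. H. Chan, I. Pak, *Log-concave poset inequalities*, arXiv:2110.10740.

[DM] J. A. De Loera, T. B. McAllister, *Vertices of Gelfand–Tsetlin polytopes*, Discrete Comput. Geom. 32 (2004).

[HMMS] J. Huh, J. Matherne, K. Mészáros, A. St. Dizier, *Logarithmic concavity of Schur and related polynomials*, Trans. Amer. Math. Soc. 375 (2022).

[Hum] J. E. Humphreys, *Representations of Semisimple Lie Algebras in the BGG Category $\mathcal O$*, AMS, 2008.

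[LM] J. Leake, A. H. Morales, *Capacity bounds on integral flows and the Kostant partition function*, arXiv:2406.07838.

[LMY] J. Leake, M. Mohammadi Yekta, *New bounds for integer flows and Verma modules, via denormalized Lorentzian Laurent series*, arXiv:2605.15136.

[LP] D. A. Levin, Y. Peres, *Markov Chains and Mixing Times*, 2nd ed., AMS, 2017.

[LRS] M. Luby, D. Randall, A. Sinclair, *Markov chain algorithms for planar lattice structures*, SIAM J. Comput. 31 (2001).

[LV] L. Lovász, S. Vempala, *Fast algorithms for logconcave functions: sampling, rounding, integration and optimization*, FOCS 2006.

[LZ] J. Leake, Z. Zhang, *Bounding and approximating Kostka numbers*, arXiv:2611.14322.

[N1] H. Narayanan, *The computation of Kostka numbers and Littlewood–Richardson coefficients is #P-complete*, arXiv:math/0501176; journal version in J. Algebraic Combin. 24 (2006).

[N2] H. Narayanan, *Estimating certain non-zero Littlewood–Richardson coefficients*, arXiv:1306.4060.
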